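# On the asymptotics of finite energy solutions of the cubic Klein Gordon equation with a trapping potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the defocusing cubic Klein Gordon equation in $\mathbb R^3$ with a short range potential. The potential may contain an arbitrary smooth well. Far from the well it is analytic on each side of a plane, but not across it. For this explicit class, and for every mass, we prove that every finite energy solution, after subtraction of a free wave, converges in $\dot H^1$ to the set of stationary states. There is no hypothesis of smallness, symmetry, nonresonance or genericity, and no Fermi golden rule is assumed. The proof shows that solutions which do not radiate are analytic at spatial infinity, and that this is incompatible with the third harmonic generated by their tails at the plane.

## 1. Introduction

We study the real solutions of
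$$u_{tt}-\Delta u+Vu+m^2u+\lambda u^3=0,\qquad (t,x)\in\mathbb R\times\mathbb R^3,\quad \lambda=\pm1. \tag{1.1}$$
The eigenvalues of $-\Delta+V+m^2$ in $(0,m^2)$ give localized oscillations of the linear equation. The nonlinearity is expected to destroy all localized oscillations, leaving only radiation and stationary states. This is the soliton resolution, or global attraction, conjecture for (1.1), see [KKo].

For small solutions the mechanism was found by Sigal [Si] and by Soffer and Weinstein [SW]. Bambusi and Cuccagna [BC] proved scattering of small energy solutions with any number of eigenvalues. They assume nonresonance conditions and the nonlinear Fermi golden rule (FGR). Decay rates were obtained in [LLY], and other powers and dimensions are treated in [LP, CDKP, Fa]. All these results are perturbative and assume a FGR.

For large solutions there is no normal form. Global attraction is known for nonlinearities concentrated at points [KK], for damped equations [BRS], and for the radial massless critical equation with a potential [JLX]. General decomposition theorems [T1, T2, SWu] produce a free wave and a localized or weakly localized part, but do not identify the latter. The difficulty is to exclude localized motions of arbitrary size and arbitrary time dependence. To our knowledge this has not been done for (1.1) with any potential having internal modes.

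Here we exclude them for an explicit class of potentials. We look for radiation far from the well, where every localized solution is small. If such a solution is not stationary, its tail behaves like $e^{\pm i\Omega t-\kappa|x|}$, with $\Omega>0$ and $\Omega^2+\kappa^2=m^2$. Where the tail meets a singular plane of $V$, its cube emits a free wave whose wave number normal to the plane is
$$\sqrt{9\Omega^2+9\kappa^2-m^2}=\sqrt8\,m .$$
The amplitudes emitted on the two sides are two universal cubic forms, and they have no common nontrivial zero. This algebraic fact replaces the FGR.

Two issues must be dealt with. First, the spectrum of the solution may reach the threshold $m$, so that $\kappa=0$. Second, the tail need not have an asymptotic expansion. We treat both by proving that the solution extends holomorphically to complex cones at infinity, and by studying the growth of these extensions.

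Several tools come from elsewhere. The two sided Duhamel formula and the splitting into incoming and outgoing waves follow Enss [E] and Tao [T1]. The weighted virial identity is that of Froese and Herbst [FH]. The selection of points of maximal modulus is in the spirit of Wiman–Valiron theory. Harmonic generation at an interface is classical in optics [BP]. The principle that a singular coefficient must scatter appears, for the linear Helmholtz equation, in [BPS, CV].

## 2. Statement of the main result

Write $x=(x',z)\in\mathbb R^2\times\mathbb R$ and $\mathbb R^3_\pm=\{\pm z\ge0\}$. We assume the following.

**(H1)** $V$ is real and continuous, and it is smooth up to the boundary in $\mathbb R^3_+$ and in $\mathbb R^3_-$.

**(H2)** There are functions $V_\pm$, holomorphic in a cone
$$\Gamma_0=\{x\in\mathbb C^3:\ |\operatorname{Re}x|>R_0,\ |\operatorname{Im}x|<c_0|\operatorname{Re}x|\},$$
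such that $|V_\pm|\le C|x|^{-2}$ and $V=V_\pm$ in $\Gamma_0\cap\mathbb R^3_\pm$.

**(H3)** $V_+-V_-=z^ng$ for an integer $n\ge1$, where $C^{-1}|x|^{-p}\le|g|\le C|x|^{-p}$ in $\Gamma_0$ for some $p$.

Two examples, with any $W\in C_c^\infty(\mathbb R^3,\mathbb R)$, any $\varepsilon,A\neq0$ and any $\sigma\ge2$, are
$$V=W+\varepsilon|z|^3\langle x\rangle^{-9},\qquad V=-A\big(|x'|^2+(1+|z|)^2\big)^{-\sigma/2}. \tag{2.1}$$
Let $\mathcal S$ be the set of stationary $H^1$ solutions of (1.1).

**Theorem 2.1.** *Assume (H1)–(H3), $m>0$ and $\lambda=1$. For any initial datum in $H^1\times L^2$ the solution of (1.1) is global. There are finite energy solutions $\psi_\pm$ of $\psi_{tt}-\Delta\psi+m^2\psi=0$ such that, for $2<q\le6$,*
$$\lim_{t\to\pm\infty}\ \inf_{Q\in\mathcal S}\Big(\|\nabla(u(t)-\psi_\pm(t)-Q)\|_{L^2}+\|u(t)-Q\|_{L^q}\Big)=0, \tag{2.2}$$
*and $u_t(t)\to0$ in $L^2_{loc}$. If $-\Delta+V+m^2\ge0$, then $\mathcal S=\{0\}$.*

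*The same conclusion holds, with $Q=0$, if $\lambda=-1$, $-\Delta+V+m^2>0$ and the datum is small.*

**Theorem 2.2.** *Assume (H1)–(H3), $m>0$ and $\lambda=\pm1$. Any solution on $\mathbb R$ whose orbit is precompact in $H^1\times L^2$ is stationary. In particular there are no other periodic, quasiperiodic or almost periodic solutions of finite energy.*

*Remark 2.3.* Nothing is assumed on the spectrum of $-\Delta+V$. Degenerate eigenvalues, resonances among the frequencies and threshold resonances are all allowed. By (2.1), the theorems apply to any smooth well after the addition of one fixed tail of arbitrarily small size.

*Remark 2.4.* We do not prove that the remainder in (2.2) tends to zero in $L^2(\mathbb R^3)$: a part spreading with vanishing momentum is not excluded. We obtain no rate, and (H3) rules out smooth potentials. Thus Theorem 2.1 does not contain the small data theorem of [BC].

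By scaling we take $m=1$. We set
$$\mathcal L=\partial_t^2-\Delta+1,\qquad B=\sqrt{1-\Delta},\qquad F=Vu+\lambda u^3,$$
so that $\mathcal Lu=-F$. The Littlewood–Paley projections in $x$ are $P_\mu$, $\mu\in2^{\mathbb Z}$. We write $f\in X^a$ if $\langle x\rangle^{a-\varepsilon}f\in L^\infty_tL^2_x$ for all $\varepsilon>0$.

Let $\delta f(t)=f(t+\pi)+f(t)$. Two integrations by parts give
$$\delta v(t)=\int_0^\pi\sin s\,(\Delta v+\mathcal Lv)(t+s)\,ds. \tag{2.3}$$
On products of three factors, $\delta$ obeys the Leibniz rule up to signs and time translations. For $D=\partial_t^i\delta^l\partial_x^\alpha$ we set
$$\ell(D)=2l+|\alpha|,\qquad |D|=i+\ell(D),\qquad j(D)=\alpha_3 .$$

## 3. Global well posedness and nonradiating solutions

The map $u\mapsto F$ is locally Lipschitz from $H^1$ to $L^2$, and $\int Vu^2\ge-\frac14\int u^4-\|V\|_2^2$. By conservation of energy, the solutions in Theorem 2.1 are global and bounded in $H^1\times L^2$. Hence $F$ is bounded in $L^1\cap L^2$.

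We use three known facts, see [Br, GV]. The first is
$$\|P_\mu e^{isB}\|_{L^1\to L^\infty}\lesssim\begin{cases}\mu^3\langle\mu^2s\rangle^{-3/2},&\mu\le1,\\ \mu^3\langle\mu s\rangle^{-1}\langle s/\mu\rangle^{-1/2},&\mu\ge1.\end{cases} \tag{3.1}$$
The second is that free solutions of finite energy belong to $L_t^{8/3}L_x^8\cap L_t^8L_x^8$. The third is that for $V=0$ the solutions of (1.1) scatter in $H^1\times L^2$, for all data if $\lambda=1$ and for small data if $\lambda=-1$.

### 3.1 Limits of solutions

**Definition 3.1.** Let $v\in L^\infty_tL^2_x$ be real, with $G=\mathcal Lv\in L^\infty_tL^1_x$, and let $h=v_t+iBv$. We call $v$ *nonradiating* if, in the sense of tempered distributions,
$$h(t)=\int_0^\infty e^{isB}G(t-s)\,ds=-\int_{-\infty}^0e^{isB}G(t-s)\,ds. \tag{3.2}$$
A solution of (1.1) is *trapped* if it is bounded in $H^1\times L^2$, nonradiating, and $\sup_t\|u(t)\|_{L^2(|x-y|<1)}\to0$ as $|y|\to\infty$.

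Against a Schwartz function the integrands in (3.2) are $O(\langle s\rangle^{-3/2})$. Formula (3.2) says that $e^{-itB}h(t)\to0$ weakly as $t\to\pm\infty$. So solutions with precompact orbit are trapped, and Theorem 2.2 follows from the next statement.

**Theorem 3.2.** *Trapped solutions are stationary.*

Its relevance to Theorem 2.1 comes from the following lemma.

**Lemma 3.3.** *Let $u$ be as in Theorem 2.1. Then*
$$\lim_{R,T\to\infty}\ \sup_{t\ge T}\|u(t)\|_{L^q(|x|>R)}=0\qquad(2<q<6). \tag{3.3}$$
*If $t_k\to\infty$, a subsequence of $u(t_k+\cdot)$ converges, weakly in the energy space at each time, to a trapped solution.*

*Proof.* Let $h=u_t+iBu$. By dispersion, $e^{-itB}h(t)$ has a weak limit $h_+\in L^2$, and
$$h(t)=e^{itB}h(0)-\int_0^te^{isB}F(t-s)\,ds=e^{itB}h_++\int_{-\infty}^0e^{isB}F(t-s)\,ds. \tag{3.4}$$
Let $U$ be a weak limit of $u(t_k+\cdot,x_k+\cdot)$, where either $x_k=0$ or $|x_k|\to\infty$. The translated free waves in (3.4) tend weakly to zero. By dominated convergence, $U$ is nonradiating.

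If $|x_k|\to\infty$, then $U$ solves (1.1) with $V=0$, so it scatters. Its asymptotic state is zero by (3.2), hence $U=0$. Thus the local $L^2$ norms of $u$ tend to zero as $t,|x|\to\infty$. With the $H^1$ bound this gives (3.3). It follows that the limit obtained for $x_k=0$ is trapped. ∎

### 3.2 Incoming and outgoing waves

Fix a unit vector $e$ and $R\ge1$, and let $K_R=\{|x|\ge R,\ |x/|x|-e|\le\frac1{10}\}$. Finitely many such cones cover $\{|x|\ge R\}$. Let $\beta(\xi)$ be a smooth symbol, homogeneous of degree 0, equal to 1 for $\xi\cdot e\ge|\xi|/2$ and to 0 for $\xi\cdot e\le-|\xi|/2$. Let $\beta_s$ be the Fourier multiplier $\beta$ for $s>0$ and $\beta-1$ for $s<0$. By (3.2),
$$P_\mu h(t)=\int_{\mathbb R}\beta_sP_\mu e^{isB}G(t-s)\,ds. \tag{3.5}$$

Set $\nu=\min(\mu,1)$. For $x\in K_R$ and $\xi$ in the support of the symbol, we have $|x+s\xi/\langle\xi\rangle|\gtrsim|x|+\nu|s|$. For $|y|\le2c(R+\nu|s|)$, with $c$ small, integration by parts therefore bounds the kernel by
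$$C_N\,\mu^3\big\langle\mu(|x|+\nu|s|)\big\rangle^{-N}. \tag{3.6}$$
Split $G(t-s,y)$ smoothly into a *near* part, supported in this ball, and a *far* part, supported in $|y|\ge c(R+\nu|s|)$. The near part contributes to (3.5) at most
$$C_N\,\mu\langle\mu\rangle\langle\mu x\rangle^{-N}\|G\|_{L^\infty L^1}. \tag{3.7}$$

**Lemma 3.4.** *If $v$ is nonradiating, $a\ge0$ and $0<\varepsilon<1$, then, with unmarked norms in $L^\infty_tL^2_x$,*
$$\|\langle x\rangle^a\nabla v\|+\|\langle x\rangle^{a-1}v_t\|\lesssim\|\langle x\rangle^{a-1+\varepsilon}v\|+\|\langle x\rangle^{a+1+\varepsilon}G\|+\|G\|_{L^\infty L^1}.$$

*Proof.* Normalize the right hand side to 1, and consider the shell $|x|\simeq R$. The kernel of $\nabla P_{\le R^{-1+\varepsilon/2}}$ has $L^1$ norm $O(R^{-1+\varepsilon/2})$ and is negligible at distance $\gtrsim R$. So these frequencies contribute $O(R^{-a-\varepsilon/2})$ to $\nabla v$.

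For the other frequencies use $\nabla v=\operatorname{Im}\nabla B^{-1}h$ and (3.5). The near part is $O(R^{-\infty})$. For each $\mu<1$, and for all $\mu\ge1$ taken together, the far part is bounded by
$$C\nu\int(R+\nu|s|)^{-a-1-\varepsilon}ds\lesssim R^{-a-\varepsilon}.$$
There are $O(1+\log R)$ such terms, so we can sum over dyadic shells. The unit ball is covered by a change of origin.

The same argument bounds $P_{\ge1}v_t$. The equation bounds $P_{<1}v_{tt}$, and $P_{<1}v_t$ follows by interpolation in time. ∎

From here to the end of Section 7.1, $u$ is a trapped solution.

**Proposition 3.5.** *If $j(D)\le2$, then $Du\in X^{\ell(D)}$. In each closed half space $u$ is smooth, and there $Du\in X^{\min(j(D),2)}$ for all $D$.*

*Proof.* By (3.1), the integral in $s$ of $\|\beta_sB^{-1}P_\mu e^{isB}\|_{W^{1,8/7}\to L^8}$ is $O(\min(\mu,\mu^{-1})^{1/4})$. Also $\|u^3\|_{W^{1,8/7}}\lesssim\|u\|_{16/3}^2\|u\|_{H^1}$. So (3.5) and (3.7) give, for some $k\in L^1(\mathbb R)$,
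$$\|u(t)\|_{L^8(|x|>R)}\le CR^{-5/8}+\int k(s)\,\|u(t-s)\|^2_{L^{16/3}(|x|>cR)}\,ds. \tag{3.8}$$
In particular $u\in L^\infty L^8$. We have $\|u\|_{16/3}^{6/5}\lesssim\|u\|_8$, and the exterior $L^{16/3}$ norm tends to zero uniformly in time. Hence the supremum $N(R)$ of the left hand side satisfies $N(R)\le CR^{-5/8}+o(1)N(cR)$. This gives $N(R)\lesssim R^{-5/8}$.

By interpolation with $L^2$, $\|u\|_{L^6(|x|>R)}\lesssim R^{-5/9}$, so $F\in X^{5/3}$. Lemma 3.4 gives $\nabla u\in X^{2/3}$. By the Sobolev inequality $F\in X^2$, and so $\nabla u\in X^1$.

Let $v$ be a spatial difference quotient of $u$. Since $\langle x\rangle^{9/16}u\in L^\infty L^8$,
$$\|\langle x\rangle^{9/8}\mathcal Lv\|_2+\|\mathcal Lv\|_1\lesssim1+\|v\|_4\lesssim1+\|\nabla v\|_2^{3/4}.$$
Lemma 3.4 with $a=0$ then gives $u\in L^\infty H^2$. On the shell $|x|\simeq R$ we have
$$\|u\|_\infty\lesssim\|u\|_6^{1/2}\|\nabla^2u\|_2^{1/2}+R^{-1/2}\|u\|_6.$$
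We obtain in turn $|u|\lesssim\langle x\rangle^{-1/2+\varepsilon}$, $\nabla F\in X^2$, $\nabla^2u\in X^1$, and $|u|\lesssim\langle x\rangle^{-1+\varepsilon}$.

Assume the first claim for orders up to $k$. Let $|D|=k$ and $j(D)\le1$. We check that $DF\in X^{\ell(D)+2}$. This is clear for $u^2Du$. It is also clear for $D(Vu)$, which has no singular part since $V$ is continuous. In every other term all three factors have order less than $k$, and we put each in weighted $L^6$ by the inductive bound on its gradient.

Thus $Du$ is nonradiating, and Lemma 3.4 gives the claim for $\partial_xD$ and $\partial_tD$. The only operator of order $k+1$ not obtained in this way is a pure power of $\delta$, for which we use (2.3).

Finally, the equation expresses $\partial_z^2u$ through the other derivatives. Hence all derivatives are in $X^0$ in each half space, and the last claim follows by interpolation. ∎

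## 4. Analyticity at infinity

**Theorem 4.1.** *There are $R_2,c>0$ such that the restriction of $u$ to $\mathbb R^3_\pm$ extends to a function $u_\pm(t,x)$, holomorphic in $x$ in*
$$\Gamma_\pm=\{x\in\mathbb C^3:\ |x|>R_2,\ \operatorname{dist}(x,\mathbb R^3_\pm)<c|x|\}.$$
*For real $t$ and $k=i+2l$,*
$$|\partial_t^i\delta^lu_\pm|\le C^{k+1}k!\,|x|^{-2l-1}. \tag{4.1}$$
*Moreover $\mathcal Lu_\pm+V_\pm u_\pm+\lambda u_\pm^3=0$, and $u_+$ and $u_-$ have the same Cauchy data on $z=0$.*

Notice that each extension crosses the plane.

### 4.1 Two weighted estimates

Let $r=|x|$ and $\Theta(s)=(1+s^2)^{-1}$. The radius $R_1$ will be any number larger than a suitable constant.

**Lemma 4.2.** *Let $\phi=\phi_0(r)+\frac12\log\Theta((t-t_0)/r^2)$, with $r\phi_0'\ge-\frac14$. Let $w=e^\phi v$ be supported in a bounded part of $\{r\ge R_1\}$, and let $f=e^\phi\mathcal Lv$. Then, with norms in $L^2_{t,x}$,*
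$$\|w_t\|^2+\iint(\phi_r^2-1-\phi_t^2)w^2=\|\nabla w\|^2-\langle f,w\rangle, \tag{4.2}$$
$$\|\nabla w\|^2+\|w_t/r\|^2\le C\iint\big(r|\phi_r\phi_{rr}|+|(r\phi_{rr})_r|+r^{-2}\big)w^2+C\|rf\|^2. \tag{4.3}$$

*Proof.* We have $f=(\partial_t-\phi_t)^2w-(\nabla-\nabla\phi)^2w+w$. Pairing with $w$ gives (4.2).

Let $\tilde w=w_r+w/r$, so that $\|\tilde w\|=\|w_r\|$. Pairing with $rw_r+\frac32w$ gives
$$\|\nabla w\|^2+2\iint r\phi_r\tilde w^2+\iint\big(r\phi_r\phi_{rr}-\tfrac12(r\phi_{rr})_r\big)w^2=\big\langle f+2\phi_tw_t+(\phi_{tt}-\phi_t^2)w,\ rw_r+\tfrac32w\big\rangle .$$
The first two terms add up to at least $\frac12\|\nabla w\|^2$. Since $|\phi_t|+|\phi_{tt}|\lesssim r^{-2}$, Hardy's inequality bounds the right hand side by
$$C\big(\|rf\|+\|w_t/r\|+\|w/r\|\big)\|\nabla w\|.$$
Now (4.2), for the weight $\phi-\log r$, gives $\|w_t/r\|\lesssim R_1^{-1}\|\nabla w\|+\|w/r\|+\|rf\|$. This proves (4.3). ∎

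Let $\chi$ be nondecreasing, zero for $r\le R_1$, smooth for $r>R_1$ and equal to 1 for $r\ge2R_1$. We take it proportional to $(r-R_1)^6$ just to the right of $R_1$. Then $|\partial_r^i\log\chi|\lesssim\chi^{-1/2}$ for $1\le i\le3$. We work in two settings:

- **(I)** in $\mathbb R^3$, with $\varrho=r$, $\chi=\chi(\varrho)$ and $\gamma=\frac14$;
- **(II)** in $\mathbb R^3_+$, with $\varrho=r+z$, $\chi=\chi(\varrho/4)$ and $\gamma=\frac13$.

In both we define
$$[f]_{a,b}^2=\sup_{t_0}\iint\varrho^{2a-2}\chi^{2b}\,\Theta\Big(\frac{t-t_0}{\varrho^2}\Big)f^2\,dx\,dt .$$
This is finite if $f\in X^{a'}$ with $a'>a$.

In setting (I), apply (4.3) with $e^{\phi_0}=r^{a-1}\chi^b$. For $\frac34\le a\le k+1$ and $2\le b\le k$ we get
$$[\nabla v]_{a,b}+[v_t]_{a-1,b}\le Ck[v]_{a-1,b-1}+C[\mathcal Lv]_{a+1,b}. \tag{4.4}$$
The cutoff at large $r$ required by the lemma can be removed whenever these norms are finite.

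In setting (II) let
$$W=\varrho^{2a-1}\chi^{2b}\Theta\Big(\frac{t-t_0}{\varrho^2}\Big),\qquad \mathfrak m=\partial_z(W1_{z>0}),\qquad \{f\}_{a,b}^2=\sup_{t_0}\int f^2d\mathfrak m .$$
The measure $\mathfrak m$ has a part on the plane. For $a\ge\frac23$ it is positive, and
$$W\le3\varrho W_z,\qquad|\nabla'W|\le W_z,\qquad|W_t|\le3\varrho^{-1}W_z. \tag{4.5}$$
In particular $[f]_{a,b}\le2\{f\}_{a,b}$.

**Lemma 4.3.** *Let $v=Du$ with $j(D)\ge1$. For $a\ge\frac53$, $b\ge2$ and $L\ge1$, with $C$ independent of these parameters,*
$$\{v_z\}_{a,b}\le C\Big(\{\nabla'v\}_{a,b}+L\{v\}_{a-1,b-1}+L^{-1}\{\delta v\}_{a+1,b+1}+[\mathcal Lv]_{a+1,b}\Big). \tag{4.6}$$

*Proof.* Multiplying $\mathcal Lv$ by $2Wv_z$ and integrating over $z>0$ gives
$$\int\big(v_z^2+v_t^2-|\nabla'v|^2-v^2\big)d\mathfrak m=2\iint v_z\big(W\mathcal Lv+W_tv_t-\nabla'W\cdot\nabla'v\big).$$
By (4.5),
$$\tfrac14\int v_z^2\,d\mathfrak m\le C\int|\nabla'v|^2d\mathfrak m+C[\mathcal Lv]^2_{a+1,b}+\int\big(v^2-v_t^2+36\varrho^{-2}v_t^2\big)d\mathfrak m .$$

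For fixed $x$, the density $\mathsf m(t)$ of $\mathfrak m$ satisfies $|\mathsf m_t|\lesssim\varrho^{-2}\mathsf m$. For $0\le\eta\le\frac12$ and $\Lambda>0$,
$$1-(1-\eta)\tau^2\le C\big(\eta+|1+e^{i\pi\tau}|\big)\le C\big(\eta+\Lambda^2+\Lambda^{-2}|1+e^{i\pi\tau}|^2\big).$$
Apply Plancherel's theorem in $t$ to $\mathsf m^{1/2}v$, with $\eta=37\varrho^{-2}$ and $\Lambda=L/(\varrho\chi)$. This bounds the last integral above by
$$C\int\big(\Lambda^2v^2+\Lambda^{-2}|\delta v|^2\big)d\mathfrak m.$$
Raising $(a,b)$ by $(1,1)$ multiplies $\mathfrak m$ by a factor comparable to $(\varrho\chi)^2$. So (4.6) follows.

To justify the integrations, first multiply $W$ by $(1+\varrho/R)^{4/3-2a}$. This preserves (4.5) and decreases $\mathfrak m$. All integrals then converge, because $v\in X^1$ and $v_z\in X^2$ together with their derivatives. Then let $R\to\infty$. ∎

### 4.2 Estimate of the nonlinear terms

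In either setting, for $k=|D|$ let $b(k)=\max(k-9,1)$ and
$$N(D)=[Du]_{\ell(D)-\gamma,\,b(k)},\qquad N'(D)=[DF]_{\ell(D)+2-\gamma,\,b(k)}.$$
In setting (II), if $j(D)\ge1$, let also $M(D)=\{Du\}_{\ell(D)-\gamma,\,b(k)}$.

We need a pointwise bound. Apply the one dimensional Sobolev inequality in each space variable, on a cube of side $\simeq R$ contained in a half space. In time, apply it on intervals of length $\pi$, together with
$$|f(t)|\le\frac1K\sum_{i<K}|f(t+i\pi)|+\sum_{i<K}|\delta f(t+i\pi)|,\qquad K\simeq R^2.$$
For $k\ge4$ we have $b(k+6)=k-3$, and the result is
$$\chi^k\varrho^{\ell(D)+3/2-\gamma}|Du|\le Ck^3\max\{N(D'D):\ |D'|\le6,\ j(D')\le1\}. \tag{4.7}$$

All these quantities are finite. In setting (I), for $j(D)\le2$, this is Proposition 3.5. The same Sobolev argument gives $|Du|\lesssim r^{-\ell(D)-5/4}$ for $j(D)\le1$. Hence $M(D)<\infty$ when $j(D)=1$.

For larger $j$ we use (4.6) and induction on $j$. In $D(u^3)$ the factor with most $z$ derivatives goes in $L^2$. The other two have at most $j(D)-1$ such derivatives, and are bounded by the Sobolev argument. Since $R_1$ can be decreased slightly, the powers of $\chi$ play no role here. For the same reason, each $\varrho^{\ell(D)+1}Du$ is bounded on the support of $\chi$.

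For constants $C_0,E,A\ge1$ define
$$\mathcal B(D)=C_0E^{j(D)}A^{(k-9)_+}\,k!\,(k+1)^{-11}.$$

**Lemma 4.4.** *Let $k=|D|\ge30$, with $j(D)\le1$ in setting (I). Suppose that $N(D')\le2\mathcal B(D')$ when $D'$ divides $D$, and also when $|D'|\le k/2+6$ and $j(D')\le j(D)+1$. If $A$ is large, then $N'(D)\le C_1\mathcal B(D)$, where $C_1=C_1(C_0,E)$ does not depend on $A$ or $D$.*

*Proof.* Let $k'=|D'|\le k/2$ and $j(D')\le j(D)$. By (4.7), or by the preceding remark if $k'\le3$,
$$\chi^{k'}\varrho^{\ell(D')+1}|D'u|\le C(C_0,E)\,E^{j(D')}A^{k'}k'!\,(k'+1)^{-2}.$$
In $D(u^3)$ there are at most $k!/(k_1!k_2!k_3!)$ terms with orders $k_1,k_2,k_3$. Let $k_3$ be the largest. Then $k_3\ge10$, so $b(k)=k_1+k_2+b(k_3)$. Put the third factor in $L^2$ and use the pointwise bound for the other two. The powers of $A$ add up to $k-9$, and
$$\sum(k_1+1)^{-2}(k_2+1)^{-2}(k_3+1)^{-11}\lesssim(k+1)^{-11}.$$

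For $D(Vu)$, (H2) gives $|\partial^\alpha V|\le C^{k_1+1}k_1!\,\varrho^{-2-k_1}$ with $k_1=|\alpha|$. The factor $C^{k_1}$ is absorbed, since $(k-k_1-9)_+\le k-9-\frac23k_1$. ∎

### 4.3 Proof of Theorem 4.1

In setting (I) we prove $N(D)\le\mathcal B(D)$ for $j(D)\le2$, with $E=1$. Choose $C_0$ so that this holds for $|D|\le32$. For $k=|D|\ge32$ and $j(D)\le1$, (4.4) and Lemma 4.4 give inductively
$$N(\partial_xD)+N(\partial_tD)\le C(k+C_1)\mathcal B(D).$$
By (2.3),
$$N(\delta^l)\lesssim\sum_iN(\partial_i^2\delta^{l-1})+N'(\delta^{l-1}).$$
Raising the order by one multiplies $\mathcal B$ by a factor comparable to $Ak$. So the induction closes for $A$ large. By (4.7),
$$|Du|\le C^{k+1}k!\,r^{-\ell(D)-5/4}\qquad\text{for } j(D)\le1,\ r\ge2R_1. \tag{4.8}$$

In setting (II) we prove $M(D)\le\mathcal B(D)$ for $j(D)\ge1$, and $N(D)\le\mathcal B(D)$ for $j(D)=0$. Again $C_0$ takes care of $|D|\le32$. The remaining cases with $j(D)\le1$ follow from (4.8) if $A$ is large.

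For the others we use induction on $|D|+2j(D)$. If $k=|D|\ge32$ and $j(D)\ge1$, then (4.6) with $L=Ak$ gives
$$M(\partial_zD)\le C\Big(M(\nabla'D)+AkM(D)+\frac{M(\delta D)}{Ak}+N'(D)\Big)\le C\Big(\frac1E+\frac{C_1}A\Big)\mathcal B(\partial_zD).$$
All operators used here, including those in Lemma 4.4, precede $\partial_zD$ in the induction. We choose first $E$, then $C_0$, then $A$.

By (4.7), $|Du|\le C^{k+1}k!\,r^{-\ell(D)-1}$ for all $D$, for large $r$ and up to the plane. The lower half space is treated in the same way. The Taylor series in $x$ define $u_\pm$ and give (4.1). The last assertions follow by analytic continuation. ∎

## 5. Exponential decay rates

From now on $r=\sqrt{x\cdot x}$ and $\rho=\sqrt{x'\cdot x'}$ denote the holomorphic branches. We write $f\prec e^{-s\operatorname{Re}r}$ if $|f|\le C_\varepsilon e^{-(s-\varepsilon)\operatorname{Re}r}$ for all $\varepsilon>0$, uniformly in $t$. Define
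$$\kappa=\sup\{s:\ u\prec e^{-sr}\text{ in }\mathbb R^3\}\in[0,\infty].$$

A *multiplier* is a Fourier multiplier $\Psi$ in time such that $\Psi(\tau)$ or $1-\Psi(\tau)$ is in $C_c^\infty$. The *spectrum* of a function is the closed set of its time frequencies. We have
$$\mathcal L\Psi u_\pm=-V_\pm\Psi u_\pm-\lambda\Psi(u_\pm^3). \tag{5.1}$$

For $f$ bounded and holomorphic in $\Gamma_\pm$, its indicator is
$$H_f(x)=\limsup_{y\to x,\ R\to\infty}R^{-1}\log\sup_t|f(t,Ry)|.$$
We recall its standard properties, see [LG]. It is nonpositive, homogeneous of degree one, and plurisubharmonic or identically $-\infty$. By Hartogs' lemma, a continuous upper bound valid on an open set for the limit with $y=x$ also bounds $H_f$.

Suppose that $f\prec e^{-sr}$ in $\mathbb R^3_\pm$ and $s'<s$. The two constants theorem, applied in one variable at a time, gives $H_f\le-s'\operatorname{Re}r$ in a conic neighborhood of $\mathbb R^3_\pm\setminus\{0\}$. This neighborhood depends only on $s'/s$.

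If $\kappa<1$, set $\Omega=\sqrt{1-\kappa^2}$. Fix $\Pi\in C_c^\infty$ equal to 1 near $\pm3\Omega$, with support in the set where
$$|\tau|>2\Omega,\qquad\tau^2+9\kappa^2-1\ge5. \tag{5.2}$$

**Proposition 5.1.** *Let $\kappa<1$ and $e_1=(1,0,0)$. After a rotation about the $z$ axis, and possibly the reflection $z\to-z$, the following hold.*

*(a) $H_{u_-}(e_1)=-\kappa$.*

*(b) As $x\to e_1$, both $H_{u_\pm}(x)+\kappa\operatorname{Re}x_1$ and $H_{\Pi u_\pm}(x)+3\kappa\operatorname{Re}x_1$ are at most $o(|x-e_1|)$.*

*(c) $H_{\Psi u_\pm}(e_1)<-\kappa$ for every $\Psi\in C_c^\infty((-3,3)\setminus\{\pm\Omega\})$.*

We use two lemmas, proved in Appendix A. In the first, $d\in\{2,3\}$, and $\mathcal L$ is written in the coordinates $x=(r\omega,y)$, with $\omega\in S^{d-1}$ and $y\in\mathbb R^{3-d}$. For $d=2$ the radial variable is thus $\rho$.

**Lemma 5.2.** *Let $f(t,r,\omega,y)$ be bounded, of class $C^2$, and holomorphic in $r$ for $|r|$ large and $|\arg r|<\theta_0\le\pi/4$. If $d=2$, assume that its spectrum is compact. Suppose that, as $|r|\to\infty$,*
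$$|\mathcal Lf|\le o(1)|f|+G,\qquad G\prec e^{-s_*\operatorname{Re}r}.$$
*Let $s$ be the largest number $\le s_*$ such that $f\prec e^{-sr}$ for real $r$, and suppose $s>0$. Then $f\prec e^{-s\operatorname{Re}r}$ in every smaller sector. If $d=3$ and $s<s_*$, then $s^2=1-\tau^2$ for some $\tau$ in the spectrum of $f$.*

When applying this lemma we glue $u_+$ and $u_-$ along $z=0$, and still write $u$. The glued function is $C^2$ because $V_+=V_-$ on the plane.

**Lemma 5.3.** *Let $f=\Psi u_\pm$, and let $\phi$ be real and $C^1$. Suppose that $H_f-\phi$ has a local maximum at $x_0$, and that $H_f(x_0)>3H_{u_\pm}(x_0)$. Let $\zeta=2\partial\phi(x_0)$, where $\partial$ is the holomorphic gradient. Then $\zeta\cdot\zeta=1-\tau^2$ for some $\tau\in\operatorname{supp}\Psi$.*

**Proof of Proposition 5.1 for $\kappa=0$.** If both $H_{u_\pm}$ were negative on their closed real hemispheres, then $\kappa$ would be positive. So one of them vanishes at a point, and hence identically by the maximum principle. This gives (a), and (b) is trivial.

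For (c), write $\Psi=\Psi(1+e^{i\pi\tau})^{-l}\delta^l$. The kernel of $\Psi(1+e^{i\pi\tau})^{-l}$ has $L^1$ norm at most $C^{l+1}$. Now use (4.1), with $l$ a small multiple of $|x|$. ∎

**Proof of Proposition 5.1 for $0<\kappa<1$.**

*Step 1: time frequencies.* Lemma 5.2 gives $u\prec e^{-\kappa\operatorname{Re}r}$ for complex $r$ and real $\omega$. By (5.1), the lemma then applies to $\Psi u$ with $s_*=3\kappa$. So the decay rate of $\Psi u$ is greater than $\kappa$ if $\Psi$ vanishes near $\pm\Omega$. This proves (c). The rate is at least $3\kappa$ if $\Psi$ vanishes near $[-\Omega,\Omega]$.

Let $\Psi_\varepsilon$ equal 1 near $[-\Omega,\Omega]$, with support in $|\tau|<\Omega+\varepsilon$. In conic neighborhoods of $\mathbb R^3_\pm$ which do not depend on $\varepsilon$, we get
$$u_\pm^3\prec e^{-2\kappa\operatorname{Re}r},\qquad(1-\Psi_\varepsilon)u_\pm\prec e^{-2\kappa\operatorname{Re}r}. \tag{5.3}$$

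*Step 2: proof of (a).* We have $H_{u_\pm}\le-\kappa$ on the real hemispheres. Suppose that both inequalities are strict on the whole equator. Then $H_{u_\pm}\le-(\kappa+c)\operatorname{Re}r$ near the equator, for some $0<c\le\kappa$.

Let $\vartheta(\omega)$ be a cutoff supported in the open hemisphere and equal to 1 except close to the equator. For $O\in SO(3,\mathbb C)$ near the identity, apply Lemma 5.2 to $\vartheta(\omega)\Psi_\varepsilon u_\pm(t,rO\omega)$, with $s_*=\kappa+c$. It gives $s^2\ge1-(\Omega+\varepsilon)^2$.

Let $\varepsilon\to0$ and use (5.3). We find $H_{u_\pm}+\kappa\operatorname{Re}r\le0$ in a connected complex neighborhood of the closed hemisphere. This function is plurisubharmonic and negative somewhere, so it is negative everywhere. That contradicts the definition of $\kappa$.

*Step 3: a bound in a sector.* Let $O$ be a complex rotation about the $z$ axis, close to the identity. It preserves the plane, so no cutoff is needed. Apply Lemma 5.2 first to $\Psi_\varepsilon u(t,Ox)$ with $s_*=2\kappa$, and then to $\Pi u(t,Ox)$ with $s_*=3\kappa$. As above, we obtain
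$$u(t,Ox)\prec e^{-\kappa\operatorname{Re}r},\qquad\Pi u(t,Ox)\prec e^{-3\kappa\operatorname{Re}r}\qquad(x=r\omega).$$
Repeat the two applications with $d=2$, noting that $\operatorname{Re}r\ge\operatorname{Re}\rho$ for real $z$. We conclude that, for $x=(\rho\omega',z)$ with $\omega'\in S^1$,
$$u_+(t,Ox)\prec e^{-\kappa\operatorname{Re}\rho},\qquad\Pi u_+(t,Ox)\prec e^{-3\kappa\operatorname{Re}\rho}, \tag{5.4}$$
provided $|\arg\rho|\le\theta_0$, with $\theta_0$ small, and $\arg z\in\{0,\arg\rho\}$.

By the maximum principle in $z$, (5.4) holds for $\arg z$ between these two values. Now restrict to the curves $z=c\sqrt\rho$ with $|\arg c|\le\theta_0/2$. On them (5.4) is known for $\arg\rho=\pm\theta_0$. The Phragmén–Lindelöf theorem in $\rho$ gives (5.4) whenever $|\arg\rho|,|\arg z|\le\theta_0/3$.

Let $S=\{|\arg z|\le\theta_0/4\}\cup\{0\}$. For $x$ near $e_1$ with $z\in S$ we have proved
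$$H_{u_+}+\kappa\operatorname{Re}\rho\le0,\qquad H_{\Pi u_+}+3\kappa\operatorname{Re}\rho\le0. \tag{5.5}$$
The vertex is included because a sector is not thin at its vertex.

*Step 4: proof of (b).* We treat $u_+$; the other case is symmetric. Fix $\varepsilon>0$. For $\eta>0$ and $c\ll\varepsilon^2$ set
$$\sigma=\operatorname{dist}(z,S)+|x-e_1|^2,\qquad\varphi=\varepsilon\sigma+\frac\eta{c-\sigma}\quad\text{on }\{\sigma<c\}.$$
For $z\notin S$, the number $\nu=2\partial_z\operatorname{dist}(z,S)$ satisfies $|\nu|=1$ and $|\arg\nu^2|\le\pi-\theta_0/2$. For $q=1,3$, let $\zeta=2q\,\partial(\varphi-\kappa\operatorname{Re}\rho)$. A direct computation gives
$$\zeta\cdot\zeta-q^2\kappa^2=\mu^2\big(\nu^2+O(\sqrt c/\varepsilon)\big),\qquad \mu=q\,\frac{d\varphi}{d\sigma}\ge\varepsilon. \tag{5.6}$$

Take $\Psi$ equal to 1 near $\pm\Omega$ and supported where $|\tau^2-\Omega^2|<\varepsilon^2/2$. Suppose that $H_{\Psi u_+}+\kappa\operatorname{Re}\rho-\varphi$ is positive somewhere. It then has a positive maximum, at which $z\notin S$ by (5.5). Lemma 5.3 applies by (5.3), and says that (5.6), with $q=1$, equals $\Omega^2-\tau^2$. This is impossible for small $c$.

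By Step 1, $H_{(1-\Psi)u_+}<-\kappa\operatorname{Re}\rho$ near $e_1$. Letting $\eta\to0$ we get
$$H_{u_+}+\kappa\operatorname{Re}\rho\le\varepsilon\sigma\qquad\text{on }\{\sigma<c\}.$$

By this bound, Lemma 5.3 applies at any positive maximum of $H_{\Pi u_+}+3\kappa\operatorname{Re}\rho-3\varphi$. By (5.2), it says that (5.6), with $q=3$, is a negative real number. This is again impossible for small $c$. Hence $H_{\Pi u_+}+3\kappa\operatorname{Re}\rho\le3\varepsilon\sigma$. Since $\rho=x_1+O(|x-e_1|^2)$, (b) follows. ∎

## 6. The third harmonic

**Proposition 6.1.** *We have $\kappa\ge1$.*

Throughout this section we assume $\kappa<1$ and seek a contradiction. Set $w=u_+-u_-$. It has zero Cauchy data on $z=0$, and by (H3)
$$\mathcal Lw=-V_+w-z^ngu_--\lambda(u_+^2+u_+u_-+u_-^2)w. \tag{6.1}$$

### 6.1 Estimates on large complex balls

For $j\ge2$ consider complex balls $\mathbb B_j=\{|x-R_je_1|\le d_jR_j\}$. For $q\in\{1,3\}$ and $\frac12\le\mu\le2$ set
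$$\|f\|_{q,\mu}=\sup_{t\in\mathbb R,\ x\in\mathbb B_j}|f|\exp\Big(q\kappa\operatorname{Re}x_1-\frac qj|x'-R_je_1|-\mu|z|\Big).$$
Let $L_j=d_jR_j/j$ and $\mathcal M_j=\|u_-\|_{1,1/2}$. Using (b) we choose $d_j\le1/j$, and then using (a) we choose $R_j\to\infty$, so that
$$|u_\pm|e^{\kappa\operatorname{Re}x_1}+|\Pi u_\pm|e^{3\kappa\operatorname{Re}x_1}\le e^{L_j/8}\ \text{ in }\mathbb B_j,\qquad\mathcal M_j\ge e^{-L_j/j},\qquad R_j\le e^{L_j/j}. \tag{6.2}$$
Let $\mathcal C(f)$ be the supremum of $|f|+|f_z|$, with the weight for $q=1$, over $z=0$ and $|x'-R_je_1|\le\frac34d_jR_j$.

We will use the following Liouville property.

**(L)** Let $A(t,z)$ be entire in $z$, with $|A|\le Ce^{2|z|}$ and $A_{zz}=(\partial_t^2+1-q^2\kappa^2)A$. Then $A$ has no spectrum where $\tau^2+q^2\kappa^2-1>4$.

Indeed, if $\Psi\in C_c^\infty$ is supported there, then $\Psi A=\Psi(1-q^2\kappa^2-\tau^2)^{-k}\partial_z^{2k}A$. By Cauchy's estimates this tends to zero as $k\to\infty$.

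**Lemma 6.2.** *For large $j$ and $f\in\{u_+,u_-,w\}$,*
$$\|f\|_{1,\mu}\le C\big(\|\mathcal Lf\|_{1,\mu}+\mathcal C(f)+e^{-L_j/4}\big),\qquad\|\Pi f\|_{3,\mu}\le C\big(\|\mathcal L\Pi f\|_{3,\mu}+e^{-L_j/4}\big).$$

*Proof.* Suppose that, along a subsequence, one of the brackets is negligible compared with the corresponding left hand side. Choose $(t_j,x_j)$ at which half of the supremum is attained. By (6.2), the weighted function is at most $2e^{-3L_j/8}$ outside the concentric ball of half the radius. So $x_j$ lies in that smaller ball.

Translate $(t_j,x_j)$ to the origin, and divide the function by its value there. The new functions are bounded by
$$2\exp\Big(-q\kappa\operatorname{Re}x_1+\frac qj|x'|+\mu(|z_j+z|-|z_j|)\Big),$$
and their images under $\mathcal L$ tend to zero. A subsequence converges locally uniformly to a nonzero solution of the free equation, entire in $x$. By Liouville's theorem in $x'$, it has the form $e^{-q\kappa x_1}A(t,z)$, with $A$ as in (L). For $q=3$, (5.2) gives $A=0$, a contradiction.

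For $q=1$ the normalizing value is at least $e^{-\kappa R_j-o(R_j)}$ in modulus. By (c) and (L), the spectrum of $A$ is contained in $\{\pm\Omega\}$. Hence
$$A=e^{i\Omega t}y_+(z)+e^{-i\Omega t}y_-(z),\qquad y_\pm''=0. \tag{6.3}$$
If $z_j$ is bounded, the affine functions $y_\pm$ have zero Cauchy data at a point, because $\mathcal C(f)$ is negligible. If $|z_j|\to\infty$, the bound above makes them decay exponentially in one direction. In both cases $A=0$, a contradiction. ∎

Let $g_j=g(R_je_1)$. By (H3) and Cauchy's estimates, $g/g_j\to1$ uniformly in $\mathbb B_j$. By (6.2), $e^{-L_j/4}$ is negligible compared with each of $\mathcal M_j$, $\mathcal M_j^3$, $|g_j|\mathcal M_j$ and $|g_j|\mathcal M_j^3$.

We apply Lemma 6.2 successively, using (5.1) and (6.1). Terms with the small coefficients $V_\pm$ or $u_\pm^2$ are absorbed when they multiply the function being estimated. The factor $z^n$ costs an increase of $\mu$ by $\frac12$. We obtain $\mathcal C(u_+)=\mathcal C(u_-)\simeq\mathcal M_j$, and
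$$\|u_+\|_{1,1/2}\lesssim\mathcal M_j,\quad\|w\|_{1,1}\lesssim|g_j|\mathcal M_j,\quad\|\Pi u_-\|_{3,3/2}\lesssim\mathcal M_j^3,\quad\|\Pi w\|_{3,2}\lesssim|g_j|\mathcal M_j^3. \tag{6.4}$$

### 6.2 The nondegeneracy

**Proof of Proposition 6.1.** Choose a point $(t_j,x_j',0)$ at which half of $\mathcal C(u_-)$ is attained. Let $\mathcal N_j$ be the value of $|u_-|+|\partial_zu_-|$ there, and translate this point to the origin. By (6.4), along a subsequence the functions
$$\frac{u_-}{\mathcal N_j},\qquad\frac w{g_j\mathcal N_j},\qquad\frac{\Pi u_-}{\mathcal N_j^3},\qquad\frac{\Pi w}{g_j\mathcal N_j^3}$$
converge locally uniformly. Each limit is $e^{-q\kappa x_1}$ times a function of $(t,z)$ bounded by $Ce^{2|z|}$. Since $g_j\to0$, the sequence $u_+/\mathcal N_j$ has the same limit as the first one.

As in Lemma 6.2, the first limit is nonzero and has the form (6.3). Say $y=y_+\ne0$; the other sign is identical. The second limit is determined by its zero Cauchy data. By (6.1) it contains only the frequencies $\pm\Omega$, and its coefficient $w_1$ of $e^{i\Omega t}$ satisfies
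$$w_1''=z^ny,\qquad w_1(0)=w_1'(0)=0 .$$

The equations for the last two limits have particular solutions with frequencies $\pm3\Omega$ and polynomial coefficients. By (L) and (5.2), the limits coincide with these solutions. Their coefficients $y_3$ and $w_3$ of $e^{3i\Omega t}$ are therefore **polynomials**, and
$$y_3''+8y_3=\lambda y^3,\qquad w_3''+8w_3=z^ny_3+3\lambda y^2w_1,\qquad w_3(0)=w_3'(0)=0 .$$

We show that this forces $y=0$. After rescaling $z$ and multiplying the unknowns by constants, we may replace both $8$ and $\lambda$ by 1. Write $y=a+bz$ with $a,b\in\mathbb C$. Then $y_3=y^3-6b^2y$.

For a polynomial $f$ let
$$I_\pm(f)=\lim_{\varepsilon\downarrow0}\int_0^\infty e^{(\pm i-\varepsilon)z}f(z)\,dz,\qquad\text{so that}\quad I_\pm(z^k)=k!(\pm i)^{k+1}.$$
The Cauchy data of $w_3$ give $I_\pm(w_3''+w_3)=0$. Moreover
$$3y^2e^{\pm iz}=\big(-3(y^2\pm4iby-6b^2)e^{\pm iz}\big)''.$$
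Integrating twice by parts in the term with $w_1$, we find
$$0=I_\pm(z^ny_3+3y^2w_1)=-2\,I_\pm\big(z^n(y^3\pm6iby^2-6b^2y)\big).$$
With $c_k=\binom{n+k}k$, these two equations are equivalent to
$$a\big(a^2-6(1+2c_1+c_2)b^2\big)=0,\qquad b\big((2+c_1)a^2-2(c_1+2c_2+c_3)b^2\big)=0. \tag{6.5}$$
A solution $(a,b)\ne(0,0)$ must have $ab\neq0$, and so
$$3(2+c_1)(1+2c_1+c_2)=c_1+2c_2+c_3 .$$
Since $c_3\le c_1c_2$, the left hand side is strictly larger. Hence $y=0$, a contradiction. ∎

## 7. End of the proofs

### 7.1 Proof of Theorems 3.2 and 2.2

Take $\phi_0=sr$, with $s\ge2$, in Lemma 4.2. The coefficient of $w^2$ in (4.3) is then $O(s/r)$. Combining (4.2) and (4.3), for $R_1$ large we get
$$s\|e^\phi v\|\le C\|re^\phi\mathcal Lv\|. \tag{7.1}$$
This holds for $v$ supported in $r\ge R_1$ and decaying, with its derivatives, at an exponential rate greater than $s$.

By Proposition 6.1 and Lemma 5.2, $u\prec e^{-\operatorname{Re}r}$ on complex rays. All derivatives of $u$ are bounded in each half space, so by interpolation they inherit such bounds.

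Let $\Psi\in C_c^\infty$ be even and equal to 1 near 0, and set $f_\varepsilon=(1-\Psi(\tau/\varepsilon))u_t$. Its spectrum does not contain 0. So Lemma 5.2, with $s_*=3$, gives $f_\varepsilon\prec e^{-3r}$. Also $|(\mathcal L+V)f_\varepsilon|\le Ce^{-5r/2}$, uniformly in $\varepsilon$.

Apply (7.1) with $s=2$ to $\chi f_\varepsilon$, absorbing $V$ by taking $R_1$ large. The resulting bound is uniform in $\varepsilon$ and $t_0$. Since $\|f_\varepsilon-u_t\|_\infty\le C\varepsilon\|u\|_\infty$, it passes to the limit. By interpolation, $u_t\prec e^{-2r}$.

Now $\mathcal Lu_t=-(V+3\lambda u^2)u_t$, so Lemma 5.2 applies to $u_t$ with any $s_*$. A rate $s\ge2$ cannot satisfy $s^2=1-\tau^2$. Therefore $u_t$ decays faster than every exponential. Apply (7.1) to $\chi u_t$ and let $s\to\infty$. We get $u_t=0$ for $r>2R_1$.

Suppose that $u_t\not\equiv0$. After a translation in time, $|x|^2-t^2/2$ attains a positive maximum on the support of $u_t$. The level surface through the maximum point is noncharacteristic and strongly pseudoconvex for the wave operator, and $u_t$ vanishes on its outer side. We use Hörmander's theorem [H, Theorem 28.3.4]: an $H^1_{loc}$ solution of a wave equation with bounded potential, which vanishes on the outer side of such a surface, vanishes near the surface. This is a contradiction. ∎

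### 7.2 Proof of Theorem 2.1

We consider $t\to+\infty$. Let $t_k\to\infty$. By Lemma 3.3 and Theorem 3.2, along a subsequence $u(t_k+t)\to Q\in\mathcal S$ in $L^q$, for $2<q<6$ and every $t$. Let $\psi_+$ be the free solution associated with $h_+$ in (3.4), and set $\tilde h=h-e^{itB}h_+$. Then $\tilde h(t_k)\rightharpoonup iBQ$.

It suffices to show that $P_{\ge\mu}\tilde h(t_k)$ is precompact in $L^2$ for each dyadic $\mu\le1$. Indeed, the lower frequencies contribute $O(\mu)$ to the gradient and $O(\mu^{3/2})$ to local $L^2$ norms. Moreover free waves tend to zero in $L^6$ and in local energy.

For $t\ge T$, the analogue of (3.5) is
$$\tilde h(t)=\beta e^{i(t-T)B}\tilde h(T)-\int_{-\infty}^{t-T}\beta_se^{isB}F(t-s)\,ds. \tag{7.2}$$
So (3.8) holds for $t\ge T$, with the integral restricted to $s<t-T$. There is an additional term $f(t)\in L^{8/3}\cap L^8$, which comes from the free waves. In particular $u$ is bounded in $L^8_tL^8_x$ on unit time intervals.

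Let $E_R(t)=1_{t\ge T}\|u(t)\|_{L^8(|x|>R)}$. Given $\eta>0$, by (3.3) we have, for $T$ and $R$ large,
$$E_R\le f+CR^{-5/8}+\eta\,k*E_{cR}.$$
For small $\eta$, iteration gives $E_R\le\tilde f+CR^{-5/8}$, with $\tilde f\in L^{8/3}$ independent of $R$. Since $\|u\|_6^3\lesssim\|u\|_8^{8/3}$, for large $t$ we obtain
$$\|F(t)\|_{L^2(|x|>R)}\le\varphi(t)+CR^{-5/3},\qquad\varphi\in L^1. \tag{7.3}$$

Keep $\varphi$ fixed, and use (7.2) on the cone $K_R$ with a larger $T$. By (3.6) and density, the first term tends to zero in $L^2(K_R)$ as $t\to\infty$. For the integral we use (3.7) and (7.3). This gives
$$\limsup_{t\to\infty}\|P_{\ge\mu}\tilde h(t)\|_{L^2(|x|>R)}\le C_\mu\Big(\int_T^\infty\varphi+R^{-2/3}\Big),$$
and $T$ is arbitrary.

In the ball $|x|\le R$ we use $\tilde h(t)=\int_{-\infty}^0e^{isB}F(t-s)\,ds$. For $|s|\ge S\gg R/\mu$ and $|y|\le c\mu|s|$ the phase is nonstationary. By (7.3), the contribution of $s<-S$ to $P_{\ge\mu}\tilde h(t)$ is thus small in the ball when $S$ and $t$ are large.

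The contribution of $-S<s<0$ converges in $L^2$ along $t_k$. Indeed $u(t_k+\cdot)\to Q$ in $L^3([0,S],L^6)$, by interpolation with the $L^8_tL^8_x$ bound. This proves precompactness, and hence (2.2).

Finally, multiply the stationary equation by $Q$. This shows that $Q=0$ in the two cases listed in the theorem. ∎

## Appendix A. Proofs of Lemmas 5.2 and 5.3

### A.1 Proof of Lemma 5.2

Let $\|f(r)\|$ be the supremum over $(t,\omega,y)$. Its logarithm is subharmonic. Hence the Phragmén–Lindelöf indicator
$$I(r)=\limsup_{R\to\infty}R^{-1}\log\|f(Rr)\|$$
is convex and homogeneous, or identically $-\infty$, and the corresponding upper bounds are locally uniform. Set $k(v)=\max(I(1+iv),-s_*)$. This function is convex, and $k(0)=-s<0$.

Let $v\ne0$ be a point at which $k$ is twice differentiable and $k(v)>-s_*$. Choose a smooth $\phi$ touching $I$ strictly from above at $r_0=1+iv$. Then
$$\zeta:=2\partial\phi(r_0)=-\alpha-ik'(v),\qquad\alpha=vk'(v)-k(v)\ge s>0 .$$
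Take $R_j$ realizing the limit superior at $r_0$. Maximize $\|f(R_jr)\|e^{-R_j\phi(r)}$ on a small disc around $r_0$. The maximum points $r_j$ tend to $r_0$.

Translate to $R_jr_j$, and to a point $(t_j,\omega_j,y_j)$ at which half of $\|f(R_jr_j)\|$ is attained. On the sphere use normal coordinates $X$ dilated by $|R_jr_j|$. Divide $f$ by its value at the new origin. The resulting functions $f_j$ are locally bounded by $2e^{\operatorname{Re}(\zeta r)+o(1)}$. Moreover $\mathcal Lf_j\to0$, because $k(v)>-s_*$.

Let $\theta=\arg r_0\ne0$. The $r$ derivatives of $f_j$ are bounded by Cauchy's estimates. If $d=3$, the remaining operator $\partial_t^2-e^{-2i\theta}\Delta_X$ is elliptic. If $d=2$, the time derivatives are bounded because the spectrum is compact, and $e^{-2i\theta}\partial_X^2+\partial_y^2$ is elliptic. In both cases a subsequence converges locally uniformly.

By Liouville's theorem the limit is $e^{\zeta r}A(t,X,y)$, with $A$ bounded and nonzero. Any point $(\tau,\xi,\eta)$ in the support of $\hat A$ has $\tau$ in the spectrum of $f$, and satisfies
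$$\zeta^2=1-\tau^2+e^{-2i\theta}|\xi|^2+|\eta|^2 .$$
Taking imaginary parts gives $2\alpha k'(v)=-|\xi|^2\sin2\theta$. Hence $vk'(v)\le0$.

At points of differentiability where $k=-s_*$ we have $k'=0$. So $vk'(v)\le0$ almost everywhere, and the convex function $k$ is constant. This is the first claim. If $d=3$ and $s<s_*$, then $\zeta=-s$ and $\xi=0$, so $s^2=1-\tau^2$. ∎

### A.2 Proof of Lemma 5.3

Adding $|x-x_0|^2$ to $\phi$, we may assume that the maximum is strict. Choose $R_j$ realizing $H_f(x_0)$, and maximize $\sup_t|f(t,R_jx)|e^{-R_j\phi(x)}$ near $x_0$. The maximum points tend to $x_0$.

Translate and normalize as in A.1. The new functions are locally bounded by $2e^{\operatorname{Re}(\zeta\cdot x)+o(1)}$, uniformly in $t$. By (5.1) and the inequality $H_f(x_0)>3H_{u_\pm}(x_0)$, their images under $\mathcal L$ tend to zero.

By Cauchy's estimates, the equation and Liouville's theorem, a subsequence converges to $c(t)e^{\zeta\cdot x}$. Here $c$ is bounded and nonzero, its spectrum lies in $\operatorname{supp}\Psi$, and $c''+(1-\zeta\cdot\zeta)c=0$. The claim follows. ∎
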